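# Serre weights in the higher coherent cohomology of Hilbert modular varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be a prime unramified in a totally real field $F$, and let $\rho$ be an irreducible two-dimensional mod $p$ representation of its absolute Galois group. We prove that, in weights with $|k_\tau-1|\le p-1$, the eigensystem of $\rho$ occurs in the mod $p$ coherent cohomology of Hilbert modular varieties only in the degrees predicted by characteristic zero. The range of weights is optimal and includes partial weight one. We assume either that $\rho$ is not of weight two at any prime over $p$, or that $p>[F:\mathbb Q]+1$ is inert and $\rho$ has non-solvable image. We deduce the weight part of Serre's Conjecture in all cohomological degrees for the regular weights in this range, and cases of its necessity half in partial weight one.

## 1. Introduction

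### 1.1. Geometric Serre weights

Let $F$ be a totally real field of degree $d>1$ in which $p$ is unramified, and let $\Sigma$ be its set of embeddings. Let $\rho:G_F\to \mathrm{GL}_2(\overline{\mathbb F}_p)$ be continuous and irreducible.

Buzzard, Diamond and Jarvis [BDJ] predicted the weights in which $\rho$ appears in the étale cohomology of Shimura curves. Their conjecture is a theorem under a Taylor–Wiles hypothesis [GLS, GK]. Diamond and Sasaki [DS], following Edixhoven [E], posed the corresponding problem for sections of the automorphic line bundles $\mathcal L^{k,l}$ on mod $p$ Hilbert modular varieties, where $k,l\in\mathbb Z^\Sigma$. They also proposed the study of the higher cohomology of these bundles [DS, §1.1], which is our subject.

The first question is in which degrees $\rho$ can occur. Put
$$n_-(k)=\#\{\tau: k_\tau\le 0\},\qquad n_+(k)=\#\{\tau:k_\tau\le 1\}.$$
In characteristic zero, cusp forms contribute to the degrees from $n_-(k)$ to $n_+(k)$. The method of Calegari and Geraghty [CG] requires the same bounds for torsion classes.

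### 1.2. The vanishing theorem

For $v\mid p$, we say that $\rho$ is *of weight two at $v$* if some twist of $\rho|_{G_{F_v}}$ has a semistable lift whose labelled Hodge–Tate weights are all $\{0,1\}$. We call the irreducible representation $\rho$ *admissible* if one of the following holds:

* **(a)** $\rho$ is not of weight two at any $v\mid p$;
* **(b)** $p$ is inert in $F$, $p>d+1$, and $\rho$ has non-solvable image.

**Theorem A.** *Suppose that $\rho$ is admissible and occurs in degree $a$ and weight $(k,l)$.*

1. *If $2-p\le k_\tau\le p+1$ for all $\tau$, then $a\le n_+(k)$.*
2. *If $1-p\le k_\tau\le p$ for all $\tau$, then $a\ge n_-(k)$.*

In particular, if $1\le k_\tau\le p+1$ for all $\tau$, then the localised cohomology lies in degrees $0,\dots,\#\{\tau:k_\tau=1\}$. There is no parity condition on $k$. In case (a), $p$ may be small compared with $d$, and no Taylor–Wiles hypothesis is needed. The two-sided conclusion fails if one allows $|k_\tau-1|=p$ (§7.3).

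### 1.3. Serre weights in higher degree

Put $k^+_\tau=|k_\tau-1|+1$ and $l^+_\tau=\min(l_\tau,k_\tau+l_\tau-1)$. We say that $\rho$ has *crystalline lifts of weight $(k,l)$* if each $\rho|_{G_{F_v}}$ with $v\mid p$ has a crystalline lift with $\tau$-labelled weights $\{l_\tau,k_\tau+l_\tau-1\}$, in the conventions of [DS]. Algebraic modularity is defined in §3.1.

**Theorem B.** *Let $\rho$ be admissible. Suppose that $1\le|k_\tau-1|\le p-1$ for all $\tau$, or that $2\le k_\tau\le p+1$ for all $\tau$. Then $\rho$ occurs in degree $a$ and weight $(k,l)$ if and only if $a=n_-(k)$ and $\rho$ is algebraically modular of weight $(k^+,l^+)$.*

*Suppose further that $p>2$, $\rho$ is modular, and $\rho|_{G_{F(\zeta_p)}}$ is irreducible, with projective image other than $A_5$ if $p=5$. Then algebraic modularity may be replaced by the existence of crystalline lifts of weight $(k,l)$.*

**Theorem C.** *Suppose that $p\ge7$, $\rho$ is admissible and $\rho|_{G_{F(\zeta_p)}}$ is irreducible. Suppose that $|k_\tau-1|\le p-1$ for all $\tau$, and that $3\le |k_{\mathrm{Fr}\circ\tau}-1|\le p-3$ whenever $k_\tau=1$. If $\rho$ occurs in any degree in weight $(k,l)$, then it has crystalline lifts of that weight.*

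We do not treat inadmissible $\rho$, and we do not prove the converse of Theorem C.

### 1.4. Earlier work

Dimitrov [Di] and Lan–Suh [LS] proved vanishing theorems for $p$ larger than a bound involving $d$ and the sum of the components of the weight, under regularity or large image hypotheses. For étale cohomology, Caraiani and Tamiozzo [CT] proved concentration in the middle degree when the image is non-solvable; see also [P] for completed cohomology. We use [CT] only in case (b).

In degree zero, the conjectures of [DS] have been studied by Wiersema [W], S. Yang [Y] and Kansal–Levin–Savitt [KLS]. According to [KLS], D. Yang and S. Yang have announced the existence of crystalline lifts for eigenforms with $2\le k_\tau\le p+1$ when $p$ is inert. The degree zero case of Theorem B overlaps with [Y] and with that announcement. Theorem C extends the weight shifting of [DS, §11] and [W] to higher degree, and uses a local theorem of [KLS].

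### 1.5. The method

We prove a stronger statement on all Goren–Oort strata, by induction on their dimension. We regard the components of a weight as digits in base $p$, so that multiplying by a partial Hasse invariant performs a carry. In §4 we show that each digit outside $[0,p-1]$ costs at most one cohomological degree. In §5 we deduce that a Cartier operator is surjective in the highest degree where the theorem could fail. In §6 we show that it is also nilpotent there.

The use of Frobenius to reach Serre vanishing comes from [DI], and its use with fractional boundary divisors from [Ha]. Automorphic de Rham complexes are used in a similar way in [LS]. Here the induction on strata replaces the Deligne–Illusie decomposition. Restriction to strata is also central to [ERX] and [Y].

## 2. Hilbert modular varieties in characteristic $p$

In this section we fix notation and collect the geometric facts we need.

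### 2.1. General notation

Write $\mathbb F=\overline{\mathbb F}_p$. Fixing embeddings of $\overline{\mathbb Q}$ in $\mathbb C$ and $\overline{\mathbb Q}_p$, we identify $\Sigma$ with $\mathrm{Hom}(O_F,\mathbb F)$. We now denote its elements by $i,j$, and write $i+1$ for $\mathrm{Fr}\circ i$. The orbits of Frobenius are the sets $\Sigma_v$ for $v\mid p$. Let $(e_i)$ be the standard basis of $\mathbb Z^\Sigma$, and put $e_B=\sum_{i\in B}e_i$.

We work at a principal level $U=U(N)$, with $N$ prime to $p$ and sufficiently divisible. In particular, using Chevalley's theorem, we assume that every unit congruent to $1$ mod $N$ is the square of a totally positive unit congruent to $1$ mod $p$.

Let $Y$ be the fibre over $\mathbb F$ of the Hilbert modular variety of [DS, §2]. Let $X$ be a smooth toroidal compactification with boundary $\partial$, and let $\pi:X\to X^{\min}$ be the map to the minimal compactification. On $X$ we have the rank two de Rham bundles $\mathcal H_i$, their Hodge subbundles $\omega_i$, and $\delta_i=\det\mathcal H_i$. We put $\mathcal L^{k,l}=\omega^k\delta^l$.

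The $\delta_i$ are trivial as line bundles [DS, §3.6], and $\bigotimes_i\omega_i$ descends to an ample bundle on $X^{\min}$. Moreover $R^a\pi_*\mathcal L^{k,l}(-\partial)=0$ for $a>0$ [L, Thm. 8.2.1.2].

### 2.2. Goren–Oort strata

Let $Z_j$ be the divisor of the partial Hasse invariant $\mathrm{Ha}_j\in H^0(X,\omega_{j-1}^p\omega_j^{-1})$. Put
$$Z_T=\bigcap_{j\in T}Z_j,\qquad D_A=\sum_{j\in A}Z_j.$$
Then $Z_T$ is smooth of dimension $d-|T|$, and is disjoint from $\partial$ if $T\neq\emptyset$ [GO]. On $Z_j$, Verschiebung gives an isomorphism
$$\omega_{j-1}^p\omega_j\cong\delta_j.\tag{1}$$

The Kodaira–Spencer isomorphism reads $\Omega^1_X(\log\partial)=\bigoplus_i\omega_i^2\delta_i^{-1}$. The conormal bundle of $Z_j$ is its $j$th summand, by the proof of [DS, Lemma 8.2.3]. Thus
$$\Omega_T:=\Omega^1_{Z_T}(\log\partial)=\bigoplus_{i\notin T}\omega_i^2\delta_i^{-1}.$$
We write $K_T=\det\Omega_T$.

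A *chain* of $T$ of length $s\geq 1$ is a subset $\{i+1,\dots,i+s\}\subset T$ with $i,i+s+1\notin T$.

**Theorem 2.2.1** (Tian–Xiao [TX, Thm. 5.2]; see also [DK, §3]).

1. *For each chain of odd length there is a $\mathbb P^1$-bundle $\psi:Z_T\to W$ on whose fibres $\omega_i$ has degree $-1$, and $\omega_j$ has degree $0$ for $j\notin\{i,\dots,i+s\}$.*
2. *Suppose that $p$ is inert, $\emptyset\ne T\neq\Sigma$, and all chains have even length. Then $Z_T$ is Hecke-equivariantly isomorphic to the special fibre of a Shimura variety with good reduction, attached to the quaternion algebra ramified exactly at $T$.*

In case (1), the divisor $Z_j$ has degree $0$ on the fibres if $j\notin T\cup\{i,i+s+1\}$. The degree of $Z_i$ is congruent to $1$ mod $p$, and equals $1$ if $i+s+1\ne i$.

**Lemma 2.2.2.** *In case (1), let $\mathcal E$ be a successive extension of line bundles of degree $-2$ on the fibres. Then $H^a(Z_T,\mathcal E)\to H^a(Z_T,\mathcal E(Z_i))$ is zero for all $a$.*

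**Proof.** We have $\mathcal E=\Omega^1_{Z_T/W}\otimes\psi^*\mathcal E_0$ for a vector bundle $\mathcal E_0$. The Chern class of $Z_i$ in $H^1(Z_T,\Omega^1_{Z_T/W})$ generates $R^1\psi_*\Omega^1_{Z_T/W}$, because the degree of $Z_i$ is prime to $p$. Cup product with it therefore maps $H^{a-1}(W,\mathcal E_0)$ onto $H^a(Z_T,\mathcal E)$.

If $f_\alpha$ are local equations for $Z_i$, this class is represented by $d\log(f_\alpha/f_\beta)$. That cocycle is a coboundary in $\Omega^1_{Z_T/W}(Z_i)$. $\square$

### 2.3. The conjugate filtration

Let $\Phi$ denote absolute Frobenius. There is an exact sequence
$$0\to\Phi^*(\omega_{j-1}^{-1}\delta_{j-1})\to\mathcal H_j\to\Phi^*\omega_{j-1}\to0,\tag{2}$$
horizontal for the Gauss–Manin connection and the canonical connections on the outer terms. Its second map restricts to $\mathrm{Ha}_j$ on $\omega_j$.

Locally, $\mathcal H_j$ therefore has a basis $y_j,z_j$ adapted to (2), with $\nabla y_j=0$ and $\nabla z_j=y_j\otimes\eta_j$ for a closed form $\eta_j$. Katz's formula for the $p$-curvature [K, Thm. 3.2] shows that the Cartier operator $C$ sends $\eta_j$ to a generator of the summand of $\Omega^1_X(\log\partial)$ indexed by $j-1$.

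If $i\in T$, it follows that $\mathcal H_{i+1}$ has zero $p$-curvature on $Z_T$. By Cartier descent, $\mathcal H_{i+1}|_{Z_T}=\Phi^*\mathcal H'_i$, where
$$0\to\omega_i^{-1}\delta_i\to\mathcal H_i'\to\omega_i\to0.\tag{3}$$

### 2.4. Hecke operators

For a bundle $\mathcal E$ on $Z_T$ we write $H^a(\mathcal E)=H^a(Z_T,\mathcal E(-\partial))$. The ring $\mathbb T=\mathbb Z[T_{\mathfrak q},S_{\mathfrak q}:\mathfrak q\nmid Np]$ acts on these groups for all the bundles above, by pull-back and trace (see [ERX]). We normalise the action as in [DS].

All our filtrations, differential operators and Cartier operators commute with this action. Over $Y$ this holds because the correspondences are finite étale and the constructions respect prime-to-$p$ isogenies. That suffices, since the sheaves concerned are $\pi_*$-acyclic, and sections of their direct images are determined by restriction to $Y$. We take $\mathbb T$ over $\mathbb Z$ because some of these maps are only semilinear.

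Let $\mathfrak m_\rho\subset\mathbb T\otimes\mathbb F$ be the maximal ideal attached to $\rho$ as in [DS, Thm. 6.1.1]. We say that $\rho$ *occurs in degree $a$ and weight $(k,l)$* if $H^a(\mathcal L^{k,l})_{\mathfrak m_\rho}\ne0$ for some $N$ as above.

**Lemma 2.4.1.** *The map $H^a(\mathcal L^{k,l})\to H^a(X,\mathcal L^{k,l})$ is an isomorphism after localisation at $\mathfrak m_\rho$.*

**Proof.** We adapt [DS, Lemma 10.1.1]. The part of $\partial$ over a cusp is the quotient, by a group $\Delta$ of units, of a union of proper toric varieties with contractible dual complex. The bundle $\mathcal L^{k,l}$ is constant on this cover. So the cohomology of this part of $\partial$ is that of $\Delta$ with coefficients in a character.

Suppose that $\mathfrak q$ has a totally positive generator congruent to $1$ mod $Np$. Then $S_{\mathfrak q}=1$. Each cusp has two preimages at level $U\cap U_0(\mathfrak q)$. Both projections send them back to that cusp, and induce the identity on $\Delta$ and on the coefficients. The local degrees are $1$ and $\mathrm{Nm}\,\mathfrak q$, so $T_{\mathfrak q}=2$ on $H^*(\partial,\mathcal L^{k,l})$.

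If $\mathfrak m_\rho$ were in the support, $\rho$ would thus have trivial semisimplification over an abelian extension of $F$. This contradicts irreducibility. $\square$

In particular, occurrence in degree $0$ is geometric modularity in the sense of [DS].

## 3. Euler characteristics

In this section we compute localised Euler characteristics in all weights.

### 3.1. Comparison with quaternionic forms

Let $d_0\in\{0,1\}$ be congruent to $d$ mod $2$. Let $D$ be a quaternion algebra over $F$ which is split at all finite places and at exactly $d_0$ real places.

For $k\ge2$, let $S_{k,l}(U)$ be the cohomology in degree $d_0$ of the Shimura set or curve of $D$. The coefficients are the twist of $\bigotimes_i\mathrm{Sym}^{k_i-2}\mathbb F^2$ prescribed for $(k,l)$ by [DS, Def. 7.5.1].

We call $\rho$ *algebraically modular of weight $(k,l)$* if $S_{k,l}(U)_{\mathfrak m_\rho}\neq0$ for some $U$. For even $d$ this is the definite variant mentioned in [DS, §7.5]. Since $\rho$ is irreducible, the localised cohomology is an exact functor of the coefficients.

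Put $\chi_\rho(k,l)=\sum_a(-1)^a\dim H^a(\mathcal L^{k,l})_{\mathfrak m_\rho}$.

**Proposition 3.1.1.** *If some $k_i=1$, then $\chi_\rho(k,l)=0$. Otherwise*
$$\chi_\rho(k,l)=(-1)^{n_-(k)}\,2^{-d_0}\dim S_{k^+,l^+}(U)_{\mathfrak m_\rho}.$$

**Proof.** We lift to characteristic zero, using non-paritious forms as in [DLP]. Let $\mathcal O$ be a sufficiently large ring of $p$-adic integers, and let $\Gamma=F_+^\times\cap O_{F,p}^\times$. Taking positive square roots, every $m\in\frac12\mathbb Z^\Sigma$ defines a character $\alpha\mapsto\alpha^m$ from $\Gamma$ to $\mathcal O^\times$.

Let $\xi$ be the Teichmüller lift of the reduction of $\alpha^{l+k/2}$. It is trivial on $\Gamma\cap\det U$. It therefore extends to a finite order character of
$$\{b\in(\mathbb A_F^\infty)^\times:b_p\in O_{F,p}^\times\}/\det U,$$
in which the image of $\Gamma$ has finite index. This extension need not be a Hecke character.

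The bundle $\delta^l$, with its Hecke action, is obtained by descent from a trivial bundle using the character $\alpha^l$ of $\Gamma$ [DS, §§3.4, 4.5]. Replace that character by its lift $\alpha^{-k/2}\xi(\alpha)$. A unit $\mu\in U$ then acts on the tensor product with $\omega^k$ by $\mu^k(\mu^2)^{-k/2}=1$. So this product descends to a Hecke-equivariant lift $\widetilde{\mathcal L}$ of $\mathcal L^{k,l}$ over $\mathcal O$, and we may compute $\chi_\rho$ on its generic fibre.

Over $\mathbb C$, the bundle $\widetilde{\mathcal L}$ is the usual one of weight $k$ in the unitary normalisation, with Hecke action twisted by $\xi\circ\det$. By Lemma 2.4.1 and Nakayama's lemma, its localised cohomology is interior. It is therefore computed by the discrete spectrum [H, Thm. 5.3].

One-dimensional representations do not contribute. Indeed, the roots of their Hecke polynomials have ratio $\mathrm{Nm}\,\mathfrak q$. This would force $\rho$ to be scalar on $G_{F(\zeta_p)}$, and hence reducible.

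The cuspidal representations $\Pi$ that contribute are those with $\Pi_i$ the discrete series of weight $k_i^+$, or its limit, for each $i$. The factor at $i$ contributes one dimension in degree $0$ if $k_i\geq 2$, in degree $1$ if $k_i\le0$, and in each of these degrees if $k_i=1$. This proves the first assertion.

The same replacement of characters lifts the coefficient system on $D$. The character $\xi$ is unchanged, since $k^++2l^+=k+2l$. Jacquet–Langlands then gives the same $\Pi$, twisted by the same character, with multiplicity $2^{d_0}$. $\square$

### 3.2. Weight two

**Corollary 3.2.1.** *Suppose that $\rho$ is not of weight two at $v$. Suppose that $k_i=2$ for all $i\in\Sigma_v$, or that $k_i=p+1$ for all $i\in\Sigma_v$. Then $\chi_\rho(k,l)=0$.*

**Proof.** Otherwise $S_{k^+,l^+}(U)_{\mathfrak m_\rho}\ne0$. The factor at $v$ of the coefficients lifts to a twist of the trivial or Steinberg representation of $\mathrm{GL}_2(O_F/v)$. Each constituent of the other factors occurs in the reduction of a characteristic zero representation of the corresponding finite group.

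By exactness, $\rho$ arises from a cusp form of parallel weight two whose component at $v$ has an Iwahori-fixed vector up to twist. Local-global compatibility [Sk] shows that $\rho$ is of weight two at $v$, a contradiction. $\square$

## 4. Digit bundles

In this section we state the general vanishing theorem and carry out the combinatorial part of its proof.

Fix one of the conditions (a), (b). Let $\mathfrak M$ be the set of ideals $\mathfrak m_\rho\cap\mathbb T$ for irreducible $\rho$ satisfying it. The condition is preserved by twists, duality and automorphisms of $\mathbb F$. Put
$$t(\mathcal E)=\sup\{a: H^a(\mathcal E\otimes\delta^l)_{\mathfrak m}\ne0\text{ for some }l\in\mathbb Z^\Sigma,\ \mathfrak m\in\mathfrak M\}.$$
Since $l$ is arbitrary here, we omit all powers of the $\delta_i$ in §§4–6.

### 4.1. Definitions

Fix $T\subset\Sigma$. Let $\epsilon_j=1$ for $j\in T$ and $\epsilon_j=-1$ otherwise, and put
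$$g_j=pe_{j-1}+\epsilon_je_j.$$
On $Z_T$, the bundle $\omega^{g_j}$ is $\mathcal O(Z_j)$ if $j\notin T$, and is trivial if $j\in T$ by (1).

For $x\in\mathbb Z^\Sigma$ define
$$\mathcal L_T(x)=K_T\otimes\omega^{x+e_T}.$$
We call the $x_i$ its *digits*. For $B$ disjoint from $T$ we have
$$\mathcal L_T(x)|_{Z_{T\cup B}}=\mathcal L_{T\cup B}(x+e_B),\qquad \mathcal L_T(x)(D_B)|_{Z_{T\cup B}}=\mathcal L_{T\cup B}(x-e_B).\tag{4}$$
A position $i\in\Sigma_v$ is *bad* if $\Sigma_v\not\subset T$ and $x_i\notin[0,p-1]$.

**Definition 4.1.1.** Suppose that $-p\le x_i\le2p-1$ at every bad position. Choose a set, possibly empty, of positions $i$ which are not bad and satisfy $i\in T$, $i+1\notin T$. Call these positions *thick*. At each of them, replace the factor $\omega_i^{x_i}$ of $\mathcal L_T(x)$ by
$$\mathrm{Sym}^b\mathcal H_i'\otimes\omega_i^{x_i-b},\qquad b=\min(x_i,p-2).$$
The resulting bundle $\mathcal E$, together with these data, is a *digit bundle*. We write $r(\mathcal E)$ for its number of bad positions.

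By (3), a thick factor has graded pieces $\omega_i^{x_i-2m}$ for $0\le m\le b$, with $\omega_i^{x_i}$ as a quotient.

**Theorem 4.1.2.** *Every digit bundle satisfies $t(\mathcal E)\le r(\mathcal E)$.*

We argue by descending induction on $T$. Until the end of §6.3 we assume the theorem for all $T'\supsetneq T$. Let $t_0$ be the least integer $\ge1$ such that $t(\mathcal E)\le t_0$ for all digit bundles on $Z_T$ with $r(\mathcal E)=0$.

### 4.2. Fractional coordinates

The $g_j$ form a basis of $\mathbb Q^\Sigma$, so we may write $x+e_T=\sum_jc_j(x)g_j$. Explicitly,
$$x_i=pc_{i+1}-\tilde c_i,\qquad \tilde c_i=\begin{cases}c_i&\text{if } i\notin T,\\1-c_i&\text{if } i\in T.\end{cases}\tag{5}$$
The denominators of the $c_j$ are bounded independently of $x$.

**Lemma 4.2.1.** *Suppose that $\Sigma_v\not\subset T$, and consider only positions in $\Sigma_v$.*

1. *If one $c_j$ is an integer, then all are.*
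2. *If no position is bad, then all $c_j\in[0,1]$. If all $c_j\in(0,1)$, then no position is bad.*
3. *If all $c_j\in\{0,1\}$, then $i$ is bad exactly when $c_{i+1}\ne\tilde c_i$. The number of bad positions then has the parity of $|T\cap\Sigma_v|$. If $|T\cap\Sigma_v|$ is even, some such $c$ has no bad position.*

**Proof.** All of this follows from (5). For the first part of (2), note that $c_i\mapsto(x_i+\tilde c_i)/p$ is a contraction preserving $[0,1]$. The fixed point of the composite around $\Sigma_v$ therefore lies in $[0,1]$. $\square$

### 4.3. Carrying

At a bad position $i$, put $s_i=1$ if $x_i<0$ and $s_i=-1$ if $x_i\ge p$. To *carry* at a set $I$ of bad positions is to replace $x$ by
$$x'=x+\sum_{i\in I}s_ig_{i+1}.$$
We only do this when $x_j'\in[-1,p]$ for all $j\in I+1$. This is automatic if $I$ consists of all the bad positions.

**Lemma 4.3.1.** *Given such a carry for $\mathcal E$, there is a digit bundle $\mathcal E'$ with*
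$$r(\mathcal E')\le r(\mathcal E),\qquad t(\mathcal E)\le\max\{t(\mathcal E'),r(\mathcal E)\}.$$
*If $I+1$ contains a thick position, then $\mathcal E'$ has fewer thick positions than $\mathcal E$. Otherwise it has digits $x'$ and the same thick positions.*

**Proof.** Let $\mathcal G=\mathcal E\otimes\omega^{x'-x}$, and filter its thick factors at positions in $I+1$ by line bundles. The resulting digits there lie in $[1-p,p]$. So the graded pieces are digit bundles, and each of their bad positions lies in $I+1$ or is a bad position of $\mathcal E$ outside $I$. Let $\mathcal E'$ be a piece for which $t$ is largest.

Put $B^\pm=\{i+1\notin T:i\in I,\ s_i=\pm1\}$, so that $\mathcal E=\mathcal G(D_{B^-}-D_{B^+})$. In the derived category, $\mathcal O(-Z_j)$ is built from $\mathcal O$ and $\mathcal O_{Z_j}[-1]$, while $\mathcal O(Z_j)$ is built from $\mathcal O$ and $\mathcal O_{Z_j}(Z_j)$. The divisors meet transversally. Hence $\mathcal E$ is a successive extension of the objects
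$$\mathcal G(D_{B\cap B^-})|_{Z_{T\cup B}}\,[-|B\cap B^+|],\qquad B\subset B^+\cup B^-.$$

The term with $B=\emptyset$ is $\mathcal G$. For $B\neq\emptyset$, formula (4) cancels the carry $-s_{j-1}$ received at each $j\in B$. No element of $B$ follows a thick position. So the restricted bundle is filtered by digit bundles on $Z_{T\cup B}$ with at most $r(\mathcal E)-|B|$ bad positions. By induction, the shifted term has localised cohomology in degrees at most $r(\mathcal E)$. $\square$

**Proposition 4.3.2.** *If $\mathcal E$ is a digit bundle on $Z_T$ with $r=r(\mathcal E)\ge1$, then $t(\mathcal E)\le t_0+r-1$.*

**Proof.** Choose a counterexample with $r$ minimal, and then with as few thick positions as possible. By Lemma 4.3.1, every carry produces another such counterexample. Thus no carry ever lowers $r$ or reaches a thick position.

*Step 1: reduction to $c_j\in\{0,1\}$.* Carry repeatedly at all the bad positions. Each bad position $i$ is then succeeded by the bad position $i+1$. The new digit there is $p$ if $\epsilon_{i+1}s_i=1$, and is $-1$ otherwise.

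Define the *excess* at $i$ to be $c_{i+1}$ if $s_i=1$, and $c_{i+1}-1$ if $s_i=-1$. The carry adds $s_i$ to $c_{i+1}$. Formula (5) therefore shows that an excess $u$ at $i$ is succeeded by the excess $-\epsilon_{i+1}u/p$ at $i+1$.

As the denominators are bounded, every excess is zero. Each carry thus leaves $c_{i+1}\in\{0,1\}$.

Fix $v$ such that $\Sigma_v$ contains a bad position. After one circuit, $c_j\in\{0,1\}$ for all $j\in\Sigma_v$. Moreover $\Sigma_v$ contains no thick position.

*Step 2: reduction to one bad position in $\Sigma_v$.* Now carry at one bad position $i\in\Sigma_v$ at a time. This replaces $c_{i+1}$ by $1-c_{i+1}$. By Lemma 4.2.1(3), the position $i$ ceases to be bad and the status of $i+1$ is reversed.

If $\Sigma_v$ contained two bad positions, we could move one onto the other and lower $r$. So it contains exactly one, and $|T\cap\Sigma_v|$ is odd.

*Step 3: use of the $\mathbb P^1$-bundle.* Choose a chain $\{i+1,\dots,i+s\}\subset\Sigma_v$ of odd length. A circuit of the bad position replaces every $c_j$ with $j\in\Sigma_v$ by $1-c_j$. We can therefore arrange that the bad position is $i$ and that $c_i=0$. Then $c_{i+1}=1$, $x_i=p$ and $c_{i+s+1}=0$.

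It follows that $\mathcal E$ is the tensor product of $K_T(D_A)$ with factors at the other primes, where $A\subset\Sigma_v\setminus T$ contains neither $i$ nor $i+s+1$. Lemma 2.2.2 applies, and shows that
$$H^{a-1}\big(\mathcal E(Z_i)|_{Z_{T\cup\{i\}}}\big)\to H^a(\mathcal E)$$
is surjective. By (4), the bundle on the left has digit $p-1$ at $i$, and so has $r-1$ bad positions. By induction $t(\mathcal E)\le r\le t_0+r-1$, a contradiction. $\square$

## 5. The Cartier operator

In this section we use Proposition 4.3.2 to prove a surjectivity statement in degree $t_0$.

### 5.1. Frobenius on digits

Define $\varphi:\mathbb Z^\Sigma\to\mathbb Z^\Sigma$ by
$$(\varphi x)_j=\begin{cases}x_{j-1}&\text{if } j\notin T,\\ p-1-x_{j-1}&\text{if } j\in T.\end{cases}$$
This map has finite order and preserves the absence of bad positions. We have
$$\varphi x+e_T=p(x+e_T)-\sum_{j\in\Sigma}x_{j-1}g_j,\qquad c_j(\varphi x)=pc_j(x)-x_{j-1}.\tag{6}$$

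Suppose that $x$ has no bad position. Multiplying by $\prod_{j\notin T}\mathrm{Ha}_j^{x_{j-1}}$ and then applying the Cartier operator gives an additive map
$$C_x:\mathcal L_T(\varphi x)\longrightarrow K_T\otimes\Phi^*\omega^{x+e_T}\longrightarrow\mathcal L_T(x).$$

**Proposition 5.1.1.** *Let $\mathcal E$ be a digit bundle on $Z_T$ with digits $x$ and $r(\mathcal E)=0$. There is a map $H^{t_0}(\mathcal L_T(\varphi x))\to H^{t_0}(\mathcal E)$ which is surjective after localisation at any $\mathfrak m\in\mathfrak M$. If $\mathcal E=\mathcal L_T(x)$, it is induced by $C_x$.*

For the proof, put $b_j=\min(x_{j-1},p-2)$ for $j\notin T$, and $b_j=0$ for $j\in T$. Consider the bundle with connection
$$\mathcal V=\bigotimes_{j\notin T}\mathrm{Sym}^{b_j}\mathcal H_j\ \otimes\ \Phi^*\omega^{\,x+e_T-\sum_jb_je_{j-1}}.$$
Let $\mathcal D$ be its de Rham complex on $Z_T$, and let $n=\dim Z_T$. If $T=\emptyset$, we take the logarithmic complex twisted by $\mathcal O(-\partial)$. The Cartier isomorphism remains valid with this twist, which we omit from the notation.

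### 5.2. The cohomology sheaves

Let $\mathcal E^\sharp$ be the digit bundle with digits $x$ in which all permitted positions are thick. The following is a case of the relation between de Rham and Higgs cohomology studied in [O].

**Lemma 5.2.1.** *The top cohomology sheaf of $\mathcal D$ is $\mathcal E^\sharp$. The cohomology sheaf in degree $n-s$ is filtered by digit bundles with at most $s$ bad positions.*

**Proof.** If $j-1\in T$, the factor $\mathrm{Sym}^{b_j}\mathcal H_j$ is $\Phi^*\mathrm{Sym}^{b_j}\mathcal H'_{j-1}$. These factors account for the thick positions.

Filter the remaining factors using (2), by total degree in the $z_j$. The Cartier isomorphism identifies the first page of the resulting spectral sequence of sheaves with $\wedge^\bullet\Omega_T$ tensored with the Frobenius descent of $\mathrm{gr}\,\mathcal V$. Its differential is
$$\sum_j y_j\frac{\partial}{\partial z_j}\otimes C(\eta_j)\wedge .$$

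By §2.3, this page is a vector bundle tensored with a product of two-term complexes, one for each $i\notin T$. Writing $b=b_{i+1}$, the complex for $i$ is
$$\bigoplus_{m=0}^{b}\omega_i^{2m-b}\longrightarrow\bigoplus_{m=0}^{b}\omega_i^{2m-b}\otimes\omega_i^2.$$
It sends the $m$th summand to the $(m-1)$st by $m$ times an isomorphism. Since $b<p$, its kernel is $\omega_i^{-b}$ and its cokernel is $\omega_i^{b+2}$.

The sections $y_j^{b_j}$ and $z_j^{b_j}\eta_j$ are cocycles, since $d\eta_j=\eta_j\wedge\eta_j=0$. Their products with closed forms and horizontal sections represent generators of the second page. So the spectral sequence degenerates there.

The graded pieces in degree $n-s$ are therefore obtained from $\mathcal E^\sharp$ by replacing $x_i$ with $x_i-2(b_{i+1}+1)$ at $s$ positions $i\notin T$. These digits are at least $-p$. $\square$

### 5.3. Proof of Proposition 5.1.1

All cohomology groups below are localised at $\mathfrak m$. We construct surjections
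$$H^{t_0}(\mathcal L_T(\varphi x))\to H^{t_0}(\mathcal F_\emptyset)\to H^{n+t_0}(\mathcal D)\to H^{t_0}(\mathcal E^\sharp)\to H^{t_0}(\mathcal E),\tag{7}$$
where $\mathcal F_\emptyset[-n]$ is the last step of the Hodge filtration on $\mathcal D$. For this filtration the Frobenius pull-back in the definition of $\mathcal V$ is placed in degree zero.

By Kodaira–Spencer, the Hodge graded complex is a line bundle tensored with a product of two-term complexes as above, now with $b=b_j$ in the direction $j$. Put $A=\{j\notin T:x_{j-1}=p-1\}$. By (6), the graded complex is quasi-isomorphic to
$$\bigoplus_{J\subset\Sigma\setminus T}\mathcal F_J[|J|-n],\qquad \mathcal F_J=\mathcal L_T\Big(\varphi x-\sum_{j\in J}2(b_j+1)e_j\Big)(D_A).$$
By (4), $\mathcal F_J$ has a filtration with graded pieces
$$\mathcal L_{T\cup B}\Big(\varphi x-e_B-\sum_{j\in J}2(b_j+1)e_j\Big),\qquad B\subset A.\tag{8}$$
The digit at $j\in B\setminus J$ is $p-2$, and the digit at $j\in J$ is at least $-p$. So (8) is a digit bundle with at most $|J|$ bad positions.

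*The first map in (7).* The quotient $\mathcal F_\emptyset/\mathcal L_T(\varphi x)$ is filtered by the bundles (8) with $J=\emptyset$ and $B\ne\emptyset$. By induction these have no cohomology in degree $t_0\geq 1$.

*The second map.* For $J\neq\emptyset$, Proposition 4.3.2 and the induction hypothesis give $t(\mathcal F_J)\le t_0+|J|-1$. Hence $\mathcal D/\mathcal F_\emptyset[-n]$ has no cohomology in degree $n+t_0$.

*The third map.* This is an edge map of the spectral sequence for the cohomology sheaves of $\mathcal D$. The obstructions to surjectivity lie in $H^{t_0+s+1}$ of the sheaves in degrees $n-s$, for $s\ge1$. They vanish by Lemma 5.2.1 and Proposition 4.3.2.

*The fourth map.* Pass from $\mathcal E^\sharp$ to $\mathcal E$ by replacing thick factors with their quotients, one at a time. Each kernel is filtered by digit bundles with at most one bad position, so has no cohomology in degree $t_0+1$.

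Finally, if $\mathcal E=\mathcal L_T(x)$, the map $\mathcal D\to\mathcal E[-n]$ is the quotient $\mathcal V\to\Phi^*\omega^{x+e_T}$ given by (2), followed by $C$. On $\mathcal F_\emptyset$ this quotient is multiplication by $\prod\mathrm{Ha}_j^{b_j}$. The first map in (7) supplies the further factor $\prod_{j\in A}\mathrm{Ha}_j$. So the composite is induced by $C_x$. $\square$

## 6. The vanishing theorem

In this section we complete the induction and deduce Theorem A.

### 6.1. Nilpotence

**Lemma 6.1.1.** *Suppose that $x$ has no bad position, and let $A=\{j\notin T:c_j(x)=0\}$. For $\mathfrak m\in\mathfrak M$, the map*
$$H^{t_0}(\mathcal L_T(x))_{\mathfrak m}\to H^{t_0}(\mathcal L_T(x)(D_A))_{\mathfrak m}$$
*is zero. In particular its source vanishes if $A=\emptyset$.*

**Proof.** Precompose the map with $C_xC_{\varphi x}\cdots C_{\varphi^{M-1}x}$, which is surjective by Proposition 5.1.1. By (6) and the rule $fC(y)=C(f^py)$, the composite is multiplication by $\prod_{j\notin T}\mathrm{Ha}_j^{a_j}$ followed by $C^M$, where
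$$a_j=\begin{cases}p^Mc_j(x)-c_j(\varphi^Mx)&\text{if } j\notin A,\\ p^M-c_j(\varphi^Mx)&\text{if } j\in A.\end{cases}$$
By Lemma 4.2.1(2), every $a_j$ tends to infinity with $M$.

Write $e_\Sigma=\sum\gamma_jg_j$. Then $p\gamma_{i+1}=1-\epsilon_i\gamma_i$, and the contraction argument gives $\gamma_j\in[0,1]$. So arbitrarily high powers of $\bigotimes_i\omega_i$ have the form $\mathcal O(\sum_{j\notin T}m_jZ_j)$ on $Z_T$, with $m_j\geq 0$.

By Serre vanishing, we can choose such a power whose tensor product with each of the finitely many bundles $\mathcal L_T(\varphi^Mx)$ has no higher cohomology. For $T=\emptyset$ we apply Serre vanishing on $X^{\min}$, using §2.1. For large $M$ we have $a_j\geq m_j$ for all $j$, so the composite factors through a zero group. $\square$

It remains to treat $A\neq\emptyset$. This is the only point at which admissibility is used.

### 6.2. Case (a)

Call $\mathcal L_T(x)$, for arbitrary $x$, *canonical at $v$* if $c_j\in\{0,1\}$ for $j\in\Sigma_v\setminus T$ and $c_j\in\mathbb Z$ for $j\in\Sigma_v\cap T$. Equivalently, it has the form $K_T(D_B)\otimes\mathcal G$, with $B\subset\Sigma_v\setminus T$ and $\mathcal G$ a product of powers of the $\omega_i$ for $i\notin\Sigma_v$.

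We add the following assertion to the induction:

> $(*_T)$ A line bundle on $Z_T$ which is canonical at some $v$ has no cohomology after localisation at any $\mathfrak m\in\mathfrak M$.

Assume $(*_{T'})$ for $T'\supsetneq T$. By adjunction, the following maps between bundles canonical at $v$ have cokernels canonical at $v$ on a smaller stratum. They therefore induce isomorphisms on localised cohomology:
$$\begin{gathered}\text{multiplication by }\mathrm{Ha}_j\text{ for }j\in\Sigma_v\setminus T\text{, raising }c_j\text{ from }0\text{ to }1;\\ \text{multiplication by }\mathrm{Ha}_j\text{ for }j\notin\Sigma_v\cup T.\end{gathered}\tag{9}$$

In Lemma 6.1.1, the bundle $\mathcal L_T(x)$ is canonical at every $v$ for which $\Sigma_v$ meets $A$, by Lemma 4.2.1. The zero map of that lemma is thus an isomorphism by (9). So $H^{t_0}(\mathcal L_T(x))_{\mathfrak m}=0$ whenever $x$ has no bad position.

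By Proposition 5.1.1, the same holds for all digit bundles with $r=0$. The minimality of $t_0$ forces $t_0=1$, and these bundles have $t\le0$. Proposition 4.3.2 now gives Theorem 4.1.2 for $T$.

We must still prove $(*_T)$. Let $\mathcal L$ be canonical at $v$. Call a prime $u\mid p$ *odd* if $\Sigma_u\not\subset T$ and $|T\cap\Sigma_u|$ is odd.

Suppose first that $v$ is odd. By (9) we may assume $B=\emptyset$. Choose a chain of odd length in $\Sigma_v$. The map of Lemma 2.2.2 is zero, and is an isomorphism after localisation by (9). This proves $(*_T)$ in this case.

Now suppose that $v$ is not odd. Using (9) and (1), we may assume $c_j\in[0,1)$ for all $j\notin\Sigma_v$. If $c$ vanishes on $\Sigma_u$ for an odd $u$, the previous case applies at $u$. Otherwise Lemma 4.2.1 and (9) allow us to remove all the bad positions. The localised cohomology is then concentrated in degree $0$, so it suffices to show that its Euler characteristic vanishes.

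The Koszul resolution of $Z_T$ expresses this as an alternating sum of Euler characteristics on $X$. The weights that occur have $v$-component
$$2e_{\Sigma_v}+\sum_{j\in B'}(pe_{j-1}-e_j),\qquad B'\subset\Sigma_v.$$
If $B'$ is empty or equal to $\Sigma_v$, Corollary 3.2.1 applies. Otherwise there is $i\in B'$ with $i+1\notin B'$. Then $k_i=1$, and Proposition 3.1.1 applies. This completes the induction in case (a).

### 6.3. Case (b)

As in §6.2, it suffices to prove that $H^{t_0}(\mathcal L_T(x))_{\mathfrak m}=0$ when $x$ has no bad position and $c_j=0$ for some $j\notin T$. Since $p$ is inert, Lemma 4.2.1 gives $c_i\in\{0,1\}$ and $c_{i+1}=\tilde c_i$ for all $i$. On $\Sigma\setminus T$, the value of $c$ thus changes exactly across the chains of odd length.

If there is such a chain, we can choose one with $c_i=1$ and $c_{i+s+1}=0$. Then $\mathcal L_T(x)$ has degree $-1$ on the fibres of the corresponding $\mathbb P^1$-bundle, and so has no cohomology.

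Otherwise $\mathcal L_T(x)=K_T$. A twist by $\delta^l$ only replaces $\rho$ by a twist [DS, §4.6]. By Theorem 2.2.1(2), either $Z_T=X$, or $Z_T$ is the good reduction of a compact quaternionic Shimura variety.

Since $n\le p-2$, the comparison theorem [Fa, Thm. 5.3] applies to compactly supported cohomology mod $p$. It says that the Hodge–de Rham spectral sequence degenerates, and that de Rham cohomology corresponds functorially to the étale cohomology of the generic fibre under the Fontaine–Laffaille functor. For Hecke equivariance when $T=\emptyset$, see [Di].

Thus $H^{t_0}(K_T)_{\mathfrak m}\neq0$ would give a non-zero localised étale cohomology group in degree $n+t_0$. For Hilbert and quaternionic Shimura varieties and non-solvable $\rho$, those groups vanish outside degree $n$ by [CT, Thm. A and §7]. This completes the proof of Theorem 4.1.2. $\square$

### 6.4. Proof of Theorem A

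For (1), take $T=\emptyset$ and $x_i=k_i-2$ in Theorem 4.1.2. The bad positions are those with $k_i\le1$.

For (2), Serre duality pairs $H^a(\mathcal L^{k,l})$ with $H^{d-a}(X,\mathcal L^{2-k,-1-l})$, and replaces $\rho$ by a twist of its dual. Lemma 2.4.1 and part (1) give
$$d-a\le n_+(2-k)=d-n_-(k).\qquad\square$$

**Corollary 6.4.1.** *Let $\rho$ be admissible and $(k,l)$ paritious. Suppose that $2-p\le k_i\le p$ for all $i$, or that $1\le k_i\le p+1$ for all $i$. Then the localised coherent cohomology over $\mathcal O$ is computed by a complex of finite free $\mathcal O$-modules in degrees $[n_-(k),n_+(k)]$.*

*If no $k_i$ equals $1$, it is therefore free, and every localised mod $p$ class lifts to characteristic zero.*

**Proof.** A perfect complex over $\mathcal O$ has a minimal free model, whose ranks are the dimensions of its cohomology groups over the residue field. $\square$

**Remark 6.4.2.** Suppose that $p$ is odd and that $\sum_{i\in\Sigma_v}k_i$ is odd for every $v\mid p$. Then every irreducible $\rho$ occurring in weight $k$ satisfies (a). Indeed, the central character computation of [DS, Remark 6.5.1] holds in all degrees. It shows that $\chi_{\rm cyc}\det\rho$ is non-trivial on $-1\in O_{F,v}^\times$, which is impossible if $\rho$ is of weight two at $v$.

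## 7. Serre weights

In this section we prove Theorems B and C.

### 7.1. Regular weights

Under the hypotheses of Theorem B, Theorem A shows that the localised cohomology is concentrated in degree $n_-(k)$. Proposition 3.1.1 then gives
$$\dim H^{n_-(k)}(\mathcal L^{k,l})_{\mathfrak m_\rho}=2^{-d_0}\dim S_{k^+,l^+}(U)_{\mathfrak m_\rho}.$$
This proves the first assertion.

Under the further hypotheses, [GLS, GK] show that for $2\le k_i^+\le p+1$, algebraic modularity of weight $(k^+,l^+)$ is equivalent to the existence of crystalline lifts of that weight. This proves the second. $\square$

### 7.2. Partial weight one

For $\mathcal L=\mathcal L^{k,l}$, the Hodge and conjugate filtrations give exact sequences
$$0\to\mathcal L^{k+e_j,l}\to\mathcal L\otimes\mathcal H_j\to\mathcal L^{k-e_j,l+e_j}\to0,\tag{10}$$
$$0\to\mathcal L^{k-pe_{j-1},l+pe_{j-1}}\to\mathcal L\otimes\mathcal H_j\to\mathcal L^{k+pe_{j-1},l}\to0.\tag{11}$$

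**Lemma 7.2.1.** *If $p\nmid k_j-1$, then (10) and its twist by $\mathcal O(-\partial)$ split Hecke-equivariantly as sequences of sheaves of vector spaces.*

**Proof.** The $j$th component $\nabla_j$ of the connection acts on all the $\delta_i$, and on $\omega_i$ for $i\ne j$. Write a local section of the quotient as $fu^{k_j-1}$, where $u$ generates $\omega_j$ and $f$ is a section of the remaining factors. Send it to
$$\nabla_j(f)u^{k_j-1}+(k_j-1)fu^{k_j-2}\nabla_j(u).$$
This is a section of $\mathcal L\otimes\mathcal H_j$ independent of the choice of $u$. It projects to $k_j-1$ times the given section. $\square$

Put $w_i=k_i-1$. Call $k$ *separated* if $|w_i|\le p$ for all $i$, and
$$w_i=0\ \Rightarrow\ 3\le|w_{i+1}|\le p-3,\qquad |w_i|=p\ \Rightarrow\ 2\le|w_{i+1}|\le p-2.$$

**Lemma 7.2.2.** *If $k$ is separated and no $w_i$ is zero, then an admissible $\rho$ can occur in weight $(k,l)$ only in degree $n_-(k)$.*

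**Proof.** By duality it suffices to prove the upper bound. We prove $t(\omega^k)\le n_+(k)$ for all $w\in[-p,p]^\Sigma$ in which every entry $-p$ is followed by an entry $c$ with $2\le|c|\le p-2$.

We use induction on the number of entries $-p$, starting from Theorem A. Displaying only the two relevant entries of $w$, sequences (10) and (11) give
$$t(-p,c)\le\max\{t(0,c-1),\ t(0,c+1),\ t(p,c)+1\}.$$
The first two weights on the right have the same $n_+$ as $k$, and the third has one less. $\square$

**Proof of Theorem C.** We prove the assertion for all separated $k$, by induction on the number of $i$ with $w_i=0$.

If there are none, Lemma 7.2.2 and Proposition 3.1.1 show that $\rho$ is algebraically modular of weight $(k^+,l^+)$. The lifts then exist by [GLS, GK].

Suppose that $w_i=0$ for some $i\in\Sigma_v$, and put $j=i+1$. By Lemma 7.2.1, $H^a(\mathcal L^{k,l})$ is a direct summand of both
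$$H^a(\mathcal L^{k-e_j,l}\otimes\mathcal H_j)\quad\text{and}\quad H^a(\mathcal L^{k+e_j,l-e_j}\otimes\mathcal H_j).$$
Applying (11) to each, we find that $\rho$ occurs in two separated weights with fewer zero entries. By induction it has crystalline lifts of both.

In these two Hodge types the pair $\{l_i,l_i\}$ at $i$ is replaced by $\{l_i,l_i+p\}$. At $j$, one type lowers the larger weight by $1$, and the other lowers the smaller weight by $1$. All other pairs are unchanged.

These are the two operations denoted $\mu$ and $\theta$ in [KLS]. For $p\ge7$ and $[F_v:\mathbb Q_p]\ge2$, [KLS, Cor. 1.8] states that a representation with crystalline lifts of both types has one of the original type. The condition on $F_v$ holds because $w_j\neq w_i$. $\square$

### 7.3. An example

Let $F$ be quadratic, and let $p>5$ be inert in $F$. Let $f$ be the reduction of an icosahedral eigenform of parallel weight one and level prime to $p$. Its Galois representation $\rho$ satisfies (b).

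The product of $f$ with a partial Hasse invariant has weight $k=(p+1,0)$. So $\rho$ occurs in degree $0$, although $n_-(k)=1$. By duality, a twist of $\rho$ occurs in degree $2$ in weight $(1-p,2)$, for which $n_+=1$.

Thus the bound $k_\tau\ge2-p$ in Theorem A(1) and the bound $k_\tau\le p$ in Theorem A(2) cannot be relaxed.
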